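\documentclass[leqno,twoside,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Non-Euclidean packings]{Scaling laws for non-Euclidean packings and the second term in the Tammes problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Tammes problem, spherical codes, non-Euclidean elasticity, geometric rigidity}

\begin{abstract}
We study the densest packings of small equal balls in a closed Riemannian manifold. As the diameter $d$ of the balls vanishes, the optimal density tends to its Euclidean value, and we ask how much density is lost to curvature. On the $2$d sphere this is the question of the second term in the Tammes problem. There, a construction of van der Waerden from 1952 loses $O(d^{2/3})$, while the classical estimates only force a loss of order $d^2$.

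We prove that the loss is $d^{2/3+o(1)}$ on every non-flat closed manifold of dimension $2$, $8$ or $24$. In particular, the largest minimal distance between $N$ points of the unit sphere is $(8\pi/(\sqrt3N))^{1/2}-N^{-5/6+o(1)}$. The proof treats a packing as a non-Euclidean elastic body with defects. It rests on a rigidity estimate for maps defined only modulo the symmetries of a lattice.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Equal discs fit together in the plane in a hexagonal pattern, but this pattern cannot be laid on a sphere. The resulting frustration is familiar from crystals on curved substrates, which develop lines of dislocations \cite{BNT}. Its oldest mathematical form comes from the arrangement of pores on pollen grains. Tammes \cite{Ta} asked for the largest $d_N$ such that $N$ points can be placed on the unit sphere at mutual distances at least $d_N$.

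It is classical that $d_N\sim(8\pi/(\sqrt3N))^{1/2}$, which means that the density of the best packing by $N$ caps tends to the planar value $\pi/\sqrt{12}$. The bound of Fejes T\'oth \cite{FT} and its refinement by Robinson \cite{Ro} show that the density stays below this value by at least a multiple of $N^{-1}$. In the other direction, Habicht and van der Waerden \cite{HW} constructed packings which lose $O(N^{-1/6})$, and van der Waerden \cite{vdW} reduced the loss to $O(N^{-1/3})$. To our knowledge, the gap between the exponents $1/3$ and $1$ has remained open since.

The exponent $1/3$ has a simple origin. Cut the sphere into patches of size $\ell$ and fill each with a hexagonal array of caps of diameter $d$. Flattening a patch costs a fraction $\ell^2$ of its area, and the seams cost a fraction $d/\ell$. The best choice $\ell=d^{1/3}$ loses $d^{2/3}\simeq N^{-1/3}$. It is not clear that this is the best strategy. A crystal can also absorb curvature through dislocations, and a lower bound on the loss must deal with every arrangement of them.

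In this paper we show that no arrangement improves the exponent (Theorem \ref{main}). The same holds on every non-flat closed manifold of dimension $2$, $8$ or $24$, and so for spherical codes in $\R^9$ and $\R^{25}$.

The approach comes from the work of Lewicka and Pakzad \cite{LP} on non-Euclidean plates. Given a metric $g$, they measure the distance of a deformation gradient from the well $SO(n)\sqrt g$, and prove that this energy has a positive infimum unless $g$ is flat. They also obtain a rigidity estimate for it, by freezing the metric and adding its oscillation to the energy, and they use this estimate on small balls to study scaling laws. We regard the lattice coordinates of a dense packing as such a deformation, with the lost volume as its energy. Freezing the metric yields rigidity on balls of size slightly below $d^{1/3}$, and curvature then forces a definite energy in each ball (Theorem \ref{curv}).

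The main obstacle is that lattice coordinates exist only locally, and only up to the symmetries of the lattice. Hence the estimate of Friesecke, James and M\"uller \cite{FJM}, which underlies \cite{LP}, is not available. We replace it by Theorem \ref{rigid}, which assumes nothing about the defects.

\section{Overview of the main results}

For $n=2,8,24$, let $\Lambda\subset\R^n$ be respectively the hexagonal lattice, $E_8$, and the Leech lattice, scaled to have covolume $1$. Its minimal distance is $d_0=(4/3)^{1/4},\sqrt2,2$. These lattices give the densest packings of $\R^n$ \cite{FT,V,CKMRV}. A set is \emph{$d$-separated} if its points are at mutual distances at least $d$.

Let $(\M,g)$ be a smooth closed $n$-dimensional Riemannian manifold, and let $N(d)$ be the largest cardinality of its $d$-separated subsets. We define the \emph{deficit}:
$$\D(d)=1-\frac{(d/d_0)^n\,N(d)}{\mathrm{vol}\,\M}.$$

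\begin{theorem}\label{main}
Let $n\in\{2,8,24\}$.
\begin{itemize}
\item[(i)] If $g$ is not flat, then for every $\beta>2/3$ there are $c,C>0$ such that:
$$c\,d^{\beta}\le\D(d)\le C d^{2/3}\qquad\mbox{for all small } d.$$
\item[(ii)] If $g$ is flat, then $|\D(d)|\le Cd$ for all small $d$.
\end{itemize}
\end{theorem}

Thus the scaling of the deficit detects flatness, as the scaling of the plate energy does in \cite[Theorem 2.6]{LP}. For round spheres we obtain:

\begin{corollary}\label{tammes}
In the Tammes problem, as $N\to\infty$:
$$d_N=\Big(\frac{8\pi}{\sqrt3\,N}\Big)^{1/2}-N^{-5/6+o(1)}.$$
For $n=8,24$, the largest spherical code in $\mathbb S^n$ with minimal angle $\theta\to0$ has $|\mathbb S^n|\,(d_0/\theta)^n\big(1-\theta^{2/3+o(1)}\big)$ points.
\end{corollary}

\begin{remark}
The new part of Theorem \ref{main} is the lower bound in (i). The upper bound is the elementary patch construction described above. We determine the exponent but not the exact order: we do not know whether $\beta=2/3$ is allowed. The loss comes from the parameter $\alpha$ in Theorem \ref{rigid}.
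\end{remark}

We now state the three results behind the lower bound. In the first two, $\Lambda$ may be any lattice in $\R^n$, $n\ge2$. Let $G$ be the group of isometries of $\R^n$, and $\Gamma\subset G$ the subgroup preserving $\Lambda$. We write $T'$ for the linear part of an affine map $T$ and use the operator norm. For $a\in\R^n$ and $t\ge1$, set:
$$|T-S|_{a,t}=|Ta-Sa|+t|T'-S'|,\qquad \rho_{a,t}(T,S)=\min_{\gamma\in\Gamma}|\gamma T-S|_{a,t}.$$
Each $\rho_{a,t}$ is a metric on the cosets $\Gamma T$, $T\in G$.

Let $\mathcal U\subset\R^n$ be a ball, $A:\mathcal U\to\R^{n\times n}$ a matrix field, and $\mu$ a locally finite Borel measure on $\R^n$. We call a family $\{T_x\}_{x\in\mathcal U}\subset G$ a \emph{lattice field controlled by $(A,\mu)$} if, for all $x,y\in\mathcal U$ with $|x-y|\le1$:
\begin{equation}\label{field}
\min_{\gamma\in\Gamma}\Big(\big|\gamma T_yy-T_xx-T_x'A(x)(y-x)\big|+\big|(\gamma T_y)'-T_x'\big|\Big)\le\mu(B_1(x)).
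\end{equation}
One should think of $T_xx$ as the lattice coordinate of $x$. Then (\ref{field}) says that its gradient lies in the well $O(n)A(x)$, up to an error measured by $\mu$. Defects are simply the places where $\mu$ is of order one.

\begin{theorem}\label{rigid}
For every $\alpha\in(0,1/2)$ there are $\eta_0,C_0>0$, depending only on $\alpha$ and $\Lambda$, with the following property. Let $r\ge1$ be a power of $2$, and let $\{T_x\}$ be a lattice field on $B_{2r}(z)$ controlled by $(\Id,\mu)$. Assume that:
$$m:=r^{1-n}\mu(B_{2r}(z))\le\eta_0r^{-\alpha}.$$
Then there is $T\in G$ such that $\rho_{x,1}(T_x,T)\le C_0m$ for all $x\in B_r(z)$ outside a set of measure at most $4^{-n-1}|B_r|$.
\end{theorem}

Next, consider the dilated metric $g_\eps=\eps^{-2}g$. For $p\in\M$, let $A_p(x)$ be the square root of the matrix of $g_\eps$ in normal coordinates at $p$. The following is a quantitative counterpart of \cite[Theorem 2.2]{LP} for bodies with defects.

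\begin{theorem}\label{curv}
Let $\alpha\in(0,1/2)$ and $K_0>0$. There is $c>0$ such that for all small $\eps$ the following holds. Let $r$ be the power of $2$ with $r\le\eps^{-2/(3+2\alpha)}<2r$, and assume that some sectional curvature of $g$ at $p$ has absolute value at least $K_0$. Then every lattice field on $B_{2r}$ controlled by $(A_p,\mu)$ satisfies:
$$\mu(B_{2r})\ge c\,\eps^2r^{n+2}.$$
\end{theorem}

The third result turns dense packings into lattice fields. We say that two sets are \emph{$s$-close on} a ball $B$ if each point of either set that lies in $B$ is within distance $s$ of the other set. For $Y\subset\R^n$, let $e_R(Y,z)\in[0,1]$ be the infimum of those $s\le1$ for which $Y$ is $s$-close on $B_R(z)$ to a congruent copy of $\Lambda$. We put $e_R(Y,z)=1$ if there is no such $s$. Fix a smooth $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,3/4]$ and to $0$ on $[1,\infty)$, and let $\chi_\ell(x)=\chi(|x|/\ell)$.

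\begin{theorem}\label{stab}
Let $n\in\{2,8,24\}$ and $R\ge1$. There are $c,C>0$ such that for all large $\ell$ and all $d_0$-separated sets $Y\subset\R^n$:
$$c\int_{B_{\ell/2}}e_R(Y,z)~\mathrm{d}z\le\int_{\R^n}\chi_\ell^2-\sum_{y\in Y}\chi_\ell(y)^2+C\ell^{n-2}.$$
\end{theorem}

It is essential that $e_R$ appears here to the first power.

We close with the related work. Gruber \cite{Gr} proved that optimal configurations on surfaces are asymptotically hexagonal, and other asymptotically optimal spherical codes were built in \cite{HZ}. Stability of the packings in dimensions $8$ and $24$ was studied by B\"or\"oczky, Radchenko and Ramos \cite{BRR}. Our proof of Theorem \ref{stab} localizes the classical planar argument \cite{FT}, and the linear programming bound of Cohn and Elkies \cite{CE} together with their uniqueness argument. The use of hexagonal sections in Lemma \ref{flex} follows \cite{CJKT}.

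Rigidity estimates were applied to crystallization by Theil \cite{Th}. Versions with dislocations are given in \cite{MSZ,LL}, and thin sheets with a single defect are treated in \cite{KMP}. In those works the energy is quadratic in the strain, whereas ours is linear. The idea of deriving rigidity from lengths of well chosen segments goes back to John \cite{J}, and its averaged form to \cite{CoS,CC}.

\section{A rigidity estimate for lattice fields - a proof of Theorem \ref{rigid}}\label{secrigid}

In this section all radii are powers of $2$, and the field is controlled by $(\Id,\mu)$. This means that:
\begin{equation}\label{field0}
\rho_{y,1}(T_y,T_x)\le\mu(B_1(x))\qquad\mbox{for } |x-y|\le1.
\end{equation}
We write $m(a,t)=t^{1-n}\mu(B_{2t}(a))$. Two elementary facts will be used often. First:
\begin{equation}\label{change}
|T-S|_{b,s}\le k\,|T-S|_{a,t}\qquad\mbox{if } |a-b|+s\le kt,\quad k\ge1.
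\end{equation}
Second, since $\Lambda$ is discrete and its point group is finite, there is $\delta_0>0$ with:
\begin{equation}\label{discrete}
|\gamma T-T|_{a,1}\ge\delta_0\qquad\forall\gamma\in\Gamma\setminus\{\id\},\quad T\in G,\quad a\in\R^n.
\end{equation}

The proof is by induction on the radius, and it passes from radii $t\le r/L$ to the radius $r$. We shall choose a power of two $L\ge2$, then $C_0\ge1$, and finally $\eta_0$. Constants $C$ depend only on $\Lambda$ and $\alpha$. Constants $C_*$ may also depend on $L$ and $C_0$, but not on $\eta_0$ or $r$. We may therefore always assume that $C_*\eta_0$ is small.

Whenever the theorem is known for the radius $t$ and $m(a,t)\le\eta_0t^{-\alpha}$, we fix an isometry $T_{a,t}$ satisfying its conclusion on $B_t(a)$. By (\ref{field0}) we may take $T_{a,1}=T_a$.

\begin{lemma}\label{compare}
Let $s\in\{t,2t\}$ and $|a-b|\le t$. If $T_{a,t}$ and $T_{b,s}$ are defined, then:
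$$\rho_{a,t}(T_{a,t},T_{b,s})\le CC_0\big(m(a,t)+m(b,s)\big).$$
\end{lemma}

\begin{proof}
Write $T=T_{a,t}$, $S=T_{b,s}$ and $\sigma=C_0(m(a,t)+m(b,s))\le2C_0\eta_0$. Both balls contain $B=B_{t/2}((a+b)/2)$, and the two exceptional sets cover at most half of $B$. So $\rho_{x,1}(T,S)\le\sigma$ on a set $E\subset B$ with $|E|\ge|B|/2$.

Pick $x_1\in E$ and replace $T$ by an element of $\Gamma T$ with $|T-S|_{x_1,1}\le\sigma$. For any $x\in E$, the element $\gamma$ which realizes $\rho_{x,1}(T,S)$ satisfies $|\gamma'-\Id|\le2\sigma$, so it is a translation. Hence $Tx-Sx$ lies within distance $\sigma$ of a lattice vector.

Let $\omega=|T'-S'|$, which we may assume positive. Take a unit vector $v$ with $|(T'-S')v|=\omega$. Along a chord of $B$ parallel to $v$, the point $Tx-Sx$ moves on a line with speed $\omega$. It meets at most $1+Ct\omega$ balls of radius $\sigma$ centered at lattice vectors, and spends time at most $2\sigma/\omega$ in each. By Fubini's theorem:
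$$|B|/2\le|E|\le Ct^{n-1}\big(\sigma/\omega+\sigma t\big).$$
As $\sigma$ is small, we get $t\omega\le C\sigma$. Thus $|T-S|_{a,t}\le\sigma+Ct\omega\le C\sigma$.
\end{proof}

Let now $r>L$ and $\tau=r/L$, and assume that the theorem holds for all radii $t\le\tau$. For $x,y\in B_r(z)$ and $t\le\tau$, define:
$$a_{t,k}=x+\frac{kt}{2r}(y-x)\quad(0\le k\le2r/t),\qquad \Sigma_t(x,y)=\sum_k m(a_{t,k},t),$$
$$\Psi(x,y)=\sum_{t\le\tau}\Big(t^{-1/2}+(t/\tau)^\alpha\Big)\Sigma_t(x,y).$$
Consecutive points $a_{t,k}$ are at distance at most $t$, and $B_{2t}(a_{t,k})\subset B_{2r}(z)$.

Suppose that the pair $(x,y)$ is random, and that for each $s\in[0,1]$ the point $(1-s)x+sy$ has probability density at most $Cr^{-n}$. By Fubini's theorem, $\mathbb E\,m(a_{t,k},t)\le C(t/r)\,m(z,r)$. Summing over $k$ and $t$, we obtain:
\begin{equation}\label{mean}
\mathbb E\,\Sigma_t\le C\,m(z,r),\qquad \mathbb E\,\Psi\le C\,m(z,r).
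\end{equation}

Fix $\lambda\ge0$ with:
\begin{equation}\label{lambda}
\lambda\tau^\alpha\le\eta_0,
\end{equation}
and call the segment $[x,y]$ \emph{good} if $\Psi(x,y)\le\lambda$. On a good segment we have $m(a_{t,k},t)\le\lambda(\tau/t)^\alpha\le\eta_0t^{-\alpha}$, so all the isometries $T_{a_{t,k},t}$ are defined.

Composing every isometry on the left with a fixed element of $G$ only replaces $\Lambda$ by a congruent copy. Given an endpoint $x_0$ of a good segment, we may thus normalize:
\begin{equation}\label{normal}
T_{x_0,\tau}=\id.
\end{equation}
By (\ref{discrete}), the coset $\Gamma T_a$ contains at most one element $\hat T_a$ with $|\hat T_a-\id|_{a,1}<\delta_0/2$. When it exists, we define the displacement $w(a)=\hat T_aa-a$.

\begin{lemma}\label{segment}
Assume (\ref{lambda}) and (\ref{normal}). Let $[x,y]$ be good, and let either $x=x_0$ or $[x_0,x]$ be good. Then $\hat T_{a_k}$ exists at all points $a_k=a_{1,k}$, and:
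$$\max_k|\hat T_{a_k}-\id|_{a_k,1}\le C_*\lambda\tau^\alpha,\qquad \sum_k|\hat T_{a_k}'-\Id|^2\le C_*\lambda^2.$$
\end{lemma}

\begin{proof}
Apply Lemma \ref{compare} and (\ref{change}) to consecutive balls of radius $\tau$, along $[x_0,x]$ and then along $[x,y]$. Since $\Sigma_\tau\le\lambda$ on both segments, we find $S_{\tau,k}\in\Gamma T_{a_{\tau,k},\tau}$ with:
\begin{equation}\label{top}
|S_{\tau,k}-\id|_{z,r}\le C_*\lambda.
\end{equation}
Write $m_{t,k}=m(a_{t,k},t)$. Descending in $t$ and using Lemma \ref{compare} again, choose $S_{t,k}\in\Gamma T_{a_{t,k},t}$ with:
\begin{equation}\label{down}
|S_{t,k}-S_{2t,\lfloor k/2\rfloor}|_{a_{t,k},t}\le CC_0\big(m_{t,k}+m_{2t,\lfloor k/2\rfloor}\big).
\end{equation}
The ancestor of $a_k$ at level $t$ is $a_{t,\lfloor k/t\rfloor}$, and it lies within distance $t$ of $a_k$. Adding (\ref{top}) and (\ref{down}) over the ancestors gives:
$$|S_{1,k}-\id|_{a_k,1}\le C_*\Big(\lambda+\sum_{t\le\tau}\Sigma_t\Big)\le C_*\lambda\tau^\alpha.$$
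By (\ref{lambda}) this is less than $\delta_0/2$. So $S_{1,k}=\hat T_{a_k}$ and the first bound follows.

For the second bound, note that (\ref{down}) controls the difference of the linear parts with an extra factor $1/t$. Also, each point of level $t$ is the ancestor of at most $t$ points $a_k$. The triangle inequality in $\ell^2$ yields:
$$\Big(\sum_k|S_{1,k}'-\Id|^2\Big)^{1/2}\le(2r+1)^{1/2}\,\frac{C_*\lambda}{r}+CC_0\sum_{t<\tau}t^{-1/2}\big(\Sigma_t+\Sigma_{2t}\big)\le C_*\lambda.\qedhere$$
\end{proof}

Rotations affect lengths only to second order. This is why the constant $C_*$ multiplies only $\lambda^2$ in the next lemma, which will allow us to close the induction.

\begin{lemma}\label{length}
In the setting of Lemma \ref{segment}, assume that the field is also controlled by a pair $(A,\nu)$ with $\nu\le\mu$ and $\|A-\Id\|_{L^\infty}\le\lambda$. Let $h=(y-x)/(2r)$. Then for $0\le k<2r$:
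\begin{equation}\label{step}
\big|\hat T_{a_{k+1}}a_{k+1}-\hat T_{a_k}a_k-\hat T_{a_k}'A(a_k)h\big|+\big|\hat T_{a_{k+1}}'-\hat T_{a_k}'\big|\le\nu(B_1(a_k)),
\end{equation}
and moreover:
\begin{equation}\label{long}
\begin{split}
\Big|\langle w(y)-w(x),h\rangle&-\sum_{k<2r}\big\langle(A(a_k)-\Id)h,h\big\rangle\Big|\\
&\le\sum_{k<2r}\nu(B_1(a_k))+C_*\lambda^2+2r\|A-\Id\|_{L^\infty}^2.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Condition (\ref{field}) depends only on the cosets, so we may apply it to $\hat T_{a_k}$ and $\hat T_{a_{k+1}}$. Since $\nu(B_1(a_k))\le\Sigma_1\le\lambda$, the minimizing $\gamma$ satisfies $|\gamma\hat T_{a_{k+1}}-\hat T_{a_k}|_{a_{k+1},1}\le2\lambda$. By Lemma \ref{segment} and (\ref{discrete}) we get $\gamma=\id$, which proves (\ref{step}).

Hence $w(a_{k+1})-w(a_k)$ differs from $(QA(a_k)-\Id)h$ by at most $\nu(B_1(a_k))$, where $Q=\hat T_{a_k}'$. As $Q$ is orthogonal, $\langle(Q-\Id)h,h\rangle=-\frac12|(Q-\Id)h|^2$. Using $|h|\le1$, we obtain:
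$$\big|\langle(QA-\Id)h,h\rangle-\langle(A-\Id)h,h\rangle\big|\le|Q-\Id|^2+|A-\Id|^2.$$
Summing over $k$ and using Lemma \ref{segment} gives (\ref{long}).
\end{proof}

\noindent{\bf Proof of Theorem \ref{rigid}.}
{\bf 1.} For $r\le L$, join $z$ to $x\in B_r(z)$ by $r$ equal steps. Then (\ref{field0}) and (\ref{change}) give $\rho_{x,1}(T_x,T_z)\le CL^{n+1}m$. So the theorem holds for these radii, provided that $C_0\ge CL^{n+1}$.

\smallskip

{\bf 2.} Let $r>L$ and assume the theorem for radii up to $\tau=r/L$. Put $\lambda=bm$, where $b$ is a large constant. Apply (\ref{mean}) to a pair $(x,y)$ uniformly distributed in $B_r(z)\times B_r(z)$. The pairs with $\Psi>\lambda$ have relative measure at most $C/b$.

Choose points $x_0,\dots,x_n$ independently and uniformly in the balls of radius $r/(10n)$ centered at $z,z+\frac r2e_1,\dots,z+\frac r2e_n$. They form a simplex of size comparable to $r$ which is uniformly nondegenerate. If $b$ is large, depending only on $n$ and $\alpha$, then for some such choice:
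\begin{itemize}
\item all segments $[x_i,x_j]$, $i\ne j$, are good,
\item the set $E$ of those $x\in B_r(z)$ for which all $[x,x_i]$ are good has measure at least $(1-4^{-n-1})|B_r|$.
\end{itemize}
We now fix $L$ with $L^\alpha\ge b$. Then $\lambda\tau^\alpha\le b\eta_0L^{-\alpha}\le\eta_0$, so (\ref{lambda}) holds.

Normalize as in (\ref{normal}) and use Lemma \ref{length} with $(A,\nu)=(\Id,\mu)$. Since $C_*\lambda\le1$, for $x\in E\cup\{x_0,\dots,x_n\}$ and all $i$ we have:
\begin{equation}\label{pairs}
|\langle w(x)-w(x_i),x-x_i\rangle|\le Cr\lambda,\qquad|w(x)|\le C_*\lambda\tau^\alpha.
\end{equation}

\smallskip

{\bf 3.} Consider the affine map which agrees with $w$ at $x_0,\dots,x_n$. By (\ref{pairs}) on the edges of the simplex, the symmetric part of its gradient is at most $C\lambda/r$. Its skew part $W$ satisfies $|W|\le C_*\lambda\tau^\alpha/r$.

Let $v(x)=w(x_0)+W(x-x_0)$, so that $|w(x_i)-v(x_i)|\le C\lambda$. For $x\in E$, (\ref{pairs}) and the skew symmetry of $W$ give $|\langle w(x)-v(x),x-x_i\rangle|\le Cr\lambda$ for all $i$. Subtracting these inequalities from one another, we get $|w(x)-v(x)|\le C\lambda$.

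Define $T\in G$ by $Tx=x_0+w(x_0)+e^W(x-x_0)$. On $B_r(z)$:
$$|Tx-x-v(x)|\le Cr|W|^2\le C_*\lambda^2\tau^{2\alpha}/r\le\lambda.$$
Therefore:
\begin{equation}\label{pos}
|\hat T_xx-Tx|\le C\lambda\qquad\forall x\in E\cup\{x_0,\dots,x_n\}.
\end{equation}

\smallskip

{\bf 4.} Let $x\in E$. By (\ref{step}), along $[x,x_i]$ all matrices $\hat T_{a_k}'$ are within $\lambda$ of $\hat T_x'$. Summing (\ref{step}) then gives:
$$|\hat T_{x_i}x_i-\hat T_xx-\hat T_x'(x_i-x)|\le Cr\lambda.$$
Together with (\ref{pos}), this implies $|(\hat T_x'-T')(x_i-x)|\le Cr\lambda$ for all $i$, and so $|\hat T_x'-T'|\le C\lambda$. We conclude that $\rho_{x,1}(T_x,T)\le Cbm$ on $E$.

The constant $Cb$ does not depend on $C_0$. Take $C_0$ larger than both $Cb$ and the constant in step 1, and then take $\eta_0$ small. This completes the induction. \qed

\section{The energy forced by curvature - a proof of Theorem \ref{curv}}

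Here the constants may also depend on $(\M,g)$, $L$ and $C_0$. Write $A=A_p$. Choose the coordinates so that the plane spanned by $e_1,e_2$ has sectional curvature $K$ for the metric $g$, with $|K|\ge K_0$. For $|x|\le c/\eps$, the expansion of the metric in normal coordinates gives:
\begin{equation}\label{expand}
A(x)=\Id+H(x)+O(\eps^3|x|^3),\qquad|H(x)|\le C\eps^2|x|^2,\qquad|\nabla A(x)|\le C\eps^2|x|.
\end{equation}
The symmetric matrix $H(x)$ is a homogeneous quadratic polynomial with $H(x)x=0$. For $x=x_1e_1+x_2e_2$ it satisfies:
\begin{equation}\label{H}
H_{11}(x)=-\tfrac16\eps^2Kx_2^2,\qquad H_{22}(x)=-\tfrac16\eps^2Kx_1^2.
\end{equation}

{\bf 1.} Let $\kappa=\eps^2r^3$ and $m=r^{1-n}\mu(B_{2r})$. We must show that $m\ge c\kappa$, so we may assume $m\le\kappa$. The choice of $r$ gives $\kappa\le r^{-2\alpha}$. Also, $r\to\infty$ and $\eps r\to0$ as $\eps\to0$.

As in \cite[Theorem 2.3]{LP}, we freeze the metric. On $B_{2r}$ we have $|A-\Id|\le C\eps^2r^2$. Hence the field is controlled by $(\Id,\bar\mu)$, where:
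$$\bar\mu=\mu+C\eps^2r^2\,\mathrm dx,\qquad r^{1-n}\bar\mu(B_{2r})\le C\kappa.$$
We shall use the results of section \ref{secrigid} with $\bar\mu$ in place of $\mu$, and with $\nu=\mu$.

Consider the square with vertices $\xi$, $\xi+se_1$, $\xi+se_2$, $\xi+se_1+se_2$, where $s=r/2$ and $\xi$ is uniformly distributed in $B_{r/4}$. It lies in $B_r$. Apply (\ref{mean}), for both $\bar\mu$ and $\mu$, to its four sides and two diagonals. We find $\xi$ such that all six segments are good for $\bar\mu$ with $\lambda=C\kappa$, and such that on each of them:
$$\sum_k\mu(B_1(a_k))\le Cm.$$
For small $\eps$ we have $\lambda\tau^\alpha\le Cr^{-\alpha}\le\eta_0$ and $\|A-\Id\|_{L^\infty}\le\lambda$. Normalize as in (\ref{normal}) with $x_0=\xi$. Then Lemma \ref{length} applies to all six segments.

\smallskip

{\bf 2.} For a matrix field $B$, let $J_B(x,y)=\int_0^1\langle B(x+t(y-x))(y-x),y-x\rangle~\mathrm dt$. By (\ref{expand}), the sum on the left hand side of (\ref{long}) equals $J_H(x,y)/(2r)+O(\eps^2r^2+\eps^3r^4)$. All of $\eps^2r^2$, $\eps^3r^4$, $\lambda^2$ and $r\|A-\Id\|_{L^\infty}^2$ are $o(\kappa)$, uniformly in $p$. So on each of the six segments:
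\begin{equation}\label{six}
\frac1{2r}\big|\langle w(y)-w(x),y-x\rangle-J_H(x,y)\big|\le Cm+o(\kappa).
\end{equation}

For a function $F$ of a segment, let $\mathcal S(F)$ be its sum over the two diagonals minus its sum over the four sides. At each vertex, the diagonal is the sum of the two sides. Hence $\mathcal S\big(\langle w(y)-w(x),y-x\rangle\big)=0$, whatever the values of $w$. Now (\ref{six}) gives:
\begin{equation}\label{truss}
|\mathcal S(J_H)|\le Cr\big(m+o(\kappa)\big).
\end{equation}

\smallskip

{\bf 3.} We have $\mathcal S(J_B)=0$ for constant $B$, by the parallelogram law. The same holds when $B$ is affine and vanishes at the center of the square: the diagonals then contribute zero, and opposite sides cancel. Translating the square changes $H$ by an affine field. So we may compute $\mathcal S(J_H)$ on the square centered at the origin.

There the diagonals contribute zero, because $H(x)x=0$. By (\ref{H}), each side has $J_H=-\eps^2Ks^4/24$. Thus $\mathcal S(J_H)=\eps^2Ks^4/6$, and (\ref{truss}) becomes $K_0\kappa\le Cm+o(\kappa)$. This proves the theorem. \qed

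\section{Two lemmas on the lattice $\Lambda$}

Fix a basis $v_1,\dots,v_n$ of $\Lambda$.

\begin{lemma}\label{affine}
There are $s_0,C>0$ with the following property. Let $\xi\in\Lambda$ and $s\le s_0$. Let $F$ be an affine map with $\mathrm{dist}(F',O(n))\le s$ which sends each of $\xi,\xi+v_1,\dots,\xi+v_n$ to within distance $s$ of $\Lambda$. Then $|F-\gamma|_{\xi,1}\le Cs$ for some $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the affine map sending these $n+1$ points to the lattice points nearest to their images under $F$. Then $|F-\gamma|_{\xi,1}\le Cs$ and $\gamma\Lambda\subset\Lambda$. Only finitely many endomorphisms of $\Lambda$ have norm at most $2$, so $\gamma'$ is orthogonal once $s_0$ is small. Comparing covolumes gives $\gamma\Lambda=\Lambda$.
\end{proof}

For $n=8,24$ we use three standard properties of the minimal vectors of $\Lambda$, that is, its vectors of length $d_0$ (see \cite{CS,Ma}):
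\begin{itemize}
\item[(a)] they generate $\Lambda$,
\item[(b)] the matrices $v\otimes v$, with $v$ minimal, span all symmetric matrices,
\item[(c)] for each minimal $v$, the minimal vectors at angle $\pi/3$ to $v$ span $\R^n$.
\end{itemize}
We call $\xi,\zeta\in\Lambda$ \emph{neighbors} if $|\xi-\zeta|=d_0$.

\begin{lemma}\label{flex}
Let $n\in\{8,24\}$. For every $R$ there are $R'\ge R$ and $C$ such that for each $u:\Lambda\cap B_{R'}\to\R^n$ there exist a skew matrix $W$ and a vector $b$ with:
$$\max_{\xi\in\Lambda\cap B_R}|u(\xi)-W\xi-b|\le C\max\big|\langle u(\xi)-u(\zeta),\xi-\zeta\rangle\big|,$$
where the last maximum is over all pairs of neighbors in $B_{R'}$.
\end{lemma}

\begin{proof}
Call $u$ a \emph{flex} if $\langle u(\xi)-u(\zeta),\xi-\zeta\rangle=0$ for all neighbors in its domain. By linear algebra, it suffices to find $R'$ such that every flex on $\Lambda\cap B_{R'}$ has the form $W\xi+b$ on $B_R$.

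Let first $u$ be a flex on all of $\Lambda$, and let $v,v'$ be minimal vectors at angle $\pi/3$. The points $\xi-v$, $\xi$, $\xi+v$, $\xi+v'$, $\xi+v'-v$ form a strip of three equilateral triangles, which is infinitesimally rigid in its own plane. So the projection of $u$ on this plane is affine on the five points, and:
$$\langle u(\xi+v)-2u(\xi)+u(\xi-v),v'\rangle=0.$$
By (c), the second difference of $u$ along every minimal vector vanishes. By (a), all differences of $u$ of sufficiently high order then vanish, so $u$ is a polynomial. This polynomial has $\partial_v^2u=0$ for each minimal $v$, hence it is affine by (b). Using (b) once more, its gradient is skew.

Now let $V_{j,k}$ be the space of restrictions to $B_j$ of the flexes on $\Lambda\cap B_k$, for integers $j\le k$. These finite dimensional spaces decrease in $k$, so they stabilize at some $V_j$. The restriction maps $V_{j+1}\to V_j$ are onto. Hence each element of $V_j$ extends to a flex on $\Lambda$, and has the required form. Take $j\ge R$ and $R'=k$ with $V_{j,k}=V_j$.
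\end{proof}

\section{Stability of the densest packings - a proof of Theorem \ref{stab}}

Write $\Delta=\int\chi_\ell^2-\sum_{y\in Y}\chi_\ell(y)^2$. In steps 1 and 2 we define a local energy $E(Y,z,R)\ge0$, nondecreasing in $R$, with two properties:
\begin{itemize}
\item[(E1)] for $\ell\ge6R$ we have $\int_{B_{\ell/2}}E(Y,z,R)~\mathrm dz\le C_R(\Delta+C\ell^{n-2})$,
\item[(E2)] if $E(Y,0,R)=0$ for all $R$, then $Y$ is congruent to $\Lambda$.
\end{itemize}
In steps 3 and 4 we show that $e_R(Y,z)\le CE(Y,z,R'')$ for some $R''$ depending on $R$. Together with (E1), this proves the theorem.

\smallskip

{\bf 1.} Let $n=2$. Let $D_y$ be the open disc with center $y\in Y$ and radius $r_0=d_0/\sqrt3$, and let $Z$ be the complement of the union of these discs. No point lies in three discs, so:
\begin{equation}\label{incl}
1=\mathbf 1_Z+\sum_y\mathbf 1_{D_y}-\frac12\sum_{y\ne y'}\mathbf 1_{D_y\cap D_{y'}}.
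\end{equation}
If $D_y$ meets $D_{y'}$, define $\theta_{yy'}\in(0,\pi/6]$ by $\cos\theta_{yy'}=|y-y'|/(2r_0)$. Then $|D_y\cap D_{y'}|=2r_0^2\,\psi(\theta_{yy'})$, where $\psi(\theta)=\theta-\sin\theta\cos\theta$. The arcs $\partial D_y\cap D_{y'}$ are disjoint and have angles $2\theta_{yy'}$, so $\sum_{y'}\theta_{yy'}\le\pi$.

Let $k=\frac6\pi\psi(\frac\pi6)=1-\frac{3\sqrt3}{2\pi}$, and note that $\pi r_0^2(1-k)=1$. Hence:
\begin{equation}\label{omega}
\begin{split}
\omega_y&:=r_0^2\Big(\pi-\sum_{y'}\psi(\theta_{yy'})\Big)-1\\
&=r_0^2k\Big(\pi-\sum_{y'}\theta_{yy'}\Big)+r_0^2\sum_{y'}\big(k\theta_{yy'}-\psi(\theta_{yy'})\big).
\end{split}
\end{equation}
By the strict convexity of $\psi$, we have $k\theta-\psi(\theta)\ge c\,\theta(\pi/6-\theta)$ on $[0,\pi/6]$. In particular $\omega_y\ge0$.

Multiply (\ref{incl}) by $\chi_\ell^2$ and integrate. The discs and their intersections are centrally symmetric. So the mean of $\chi_\ell^2$ over $D_y$ is $\chi_\ell(y)^2+O(\ell^{-2})$, and its mean over $D_y\cap D_{y'}$ is $\frac12(\chi_\ell(y)^2+\chi_\ell(y')^2)+O(\ell^{-2})$. Only $O(\ell^2)$ terms are present, and we get:
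$$\Delta=\int_Z\chi_\ell^2+\sum_y\chi_\ell(y)^2\omega_y+O(1).$$
Therefore (E1) holds for:
$$E(Y,z,R)=|Z\cap B_R(z)|+\sum_{y\in Y\cap B_R(z)}\omega_y.$$
If this energy vanishes for all $R$, then $Y\ne\emptyset$. By (\ref{omega}), each point of $Y$ has six points of $Y$ at distance $d_0$, and they must form a regular hexagon. So $Y$ contains a copy of $\Lambda$. No further point can be added to it, which proves (E2).

\smallskip

{\bf 2.} Let $n=8$ or $24$. By \cite{V,CKMRV}, there is a radial Schwartz function $f$ with $f(0)=\hat f(0)=1$, $\hat f\ge0$, and:
\begin{equation}\label{magic}
f(x)=-\sin^2\big(\pi|x|^2/2\big)\,h(|x|)\qquad\mbox{for } |x|>d_0.
\end{equation}
Here $h$ is continuous and positive on $(d_0,\infty)$, being the Laplace transform of a function of constant sign. At $|x|=d_0$ the function $f$ has a simple zero. (This also follows by differentiating the Poisson formula for the lattice $t\Lambda$ at $t=1$.)

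Let $\sigma=\sum_{y\in Y}\delta_y$ and $\varrho=\chi_\ell\,(\sigma-\mathrm dx)$. Since $f$ is even and has integral $1$, we have $f*\chi_\ell=\chi_\ell+O(\ell^{-2})$ uniformly. Expanding $\int\hat f|\hat\varrho|^2=\iint f(x-y)~\mathrm d\varrho(x)\,\mathrm d\varrho(y)$, we obtain:
\begin{equation}\label{LP}
\Delta=\int\hat f|\hat\varrho|^2+\sum_{y\ne y'}\chi_\ell(y)\chi_\ell(y')|f(y-y')|+O(\ell^{n-2}).
\end{equation}
Fix a Schwartz function $\varphi\ge0$ with $\int\varphi=1$ and $\varphi(0)>0$, whose Fourier transform is supported in a ball $B_a$, $a<1$, on which $\hat f\ge1/2$. Then $\int\hat f|\hat\varrho|^2\ge\frac12\int|\varphi*\varrho|^2$. On $B_{2\ell/3}$ we have $\varphi*\varrho=\varphi*\sigma-1+O(\ell^{-2})$. Hence (\ref{LP}) gives (E1) for:
$$E(Y,z,R)=\int_{B_R(z)}|\varphi*\sigma-1|^2+\sum_{y\ne y'\in Y\cap B_R(z)}|f(y-y')|.$$

Suppose that this energy vanishes for all $R$. Then $\varphi*\sigma\equiv1$, so $Y$ has density $1$. Translate $Y$ so that it contains $0$. By (\ref{magic}), all $|y-y'|^2$ are even integers, so $Y$ generates an even integral lattice $\Lambda'$ of rank $n$. Its covolume is at least $1$ by integrality, and at most $1$ because $\Lambda'\supset Y$. Thus $\Lambda'$ is unimodular.

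The Poisson formula now gives $\sum_{\xi\in\Lambda'}\varphi(\cdot-\xi)\equiv1=\varphi*\sigma$. As $\varphi\ge0$ and $\varphi(0)>0$, this forces $Y=\Lambda'$. The only even unimodular lattice in $\R^n$ with minimal distance at least $d_0$ is $\Lambda$, up to isometry \cite{CS}. This proves (E2).

\smallskip

{\bf 3.} We claim that for all $R_1$ and $s_1>0$ there are $R''\ge R_1+2$ and $E_0>0$ such that:
\begin{equation}\label{qual}
E(Y,z,R'')\le E_0\quad\Longrightarrow\quad e_{R_1}(Y,z)<s_1.
\end{equation}
Otherwise, after translations, there are $d_0$-separated sets $Y_j$ with $E(Y_j,0,j)\to0$ and $e_{R_1}(Y_j,0)\ge s_1$. A subsequence converges locally to a $d_0$-separated set $Y$. The quantities $\omega_y$, $|Z\cap B_R|$, $f(y-y')$ and $\varphi*\sigma$ are continuous under this convergence. So $Y$ has zero energy and is congruent to $\Lambda$ by (E2), which is a contradiction.

\smallskip

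{\bf 4.} Fix $R$, take $R_1$ large and then $s_1$ small, and write $E=E(Y,z,R'')$. Since $e_R\le1$, we may assume that $E\le E_0$. After a rigid motion, $Y$ is $s_1$-close to $\Lambda$ on $B_{R_1}(z)$, and $|z|$ is at most the covering radius of $\Lambda$. Every lattice point $\xi$ in $B_{R_1}(z)$ has a unique partner $y(\xi)\in Y$ within distance $s_1$.

For neighbors $\xi,\zeta$ in this ball, we have:
\begin{equation}\label{bond}
0\le|y(\xi)-y(\zeta)|-d_0\le CE.
\end{equation}
For $n=2$ this follows from (\ref{omega}), because the corresponding angle $\theta$ is near $\pi/6$. For $n=8,24$ it follows from the simple zero of $f$. It remains to find a rigid motion which matches $y(\xi)$ to $\xi$ with error $CE$, for all $\xi\in\Lambda\cap B_{R+2}(z)$.

For $n=2$, match one lattice triangle and then add adjacent triangles one at a time. By (\ref{bond}), each of the boundedly many steps keeps the error of order $E$.

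For $n=8,24$, the zeros of $f$ beyond $d_0$ are exactly double, by (\ref{magic}). So $\big||y(\xi)-y(\zeta)|-|\xi-\zeta|\big|\le C\sqrt E$ for all pairs in $\Lambda\cap B_{R_1}(z)$. A spanning finite configuration depends on its mutual distances in a Lipschitz way, up to isometry. After a further rigid motion we thus have $u(\xi):=y(\xi)-\xi=O(\sqrt E)$. For neighbors, (\ref{bond}) then gives:
$$2\langle u(\xi)-u(\zeta),\xi-\zeta\rangle=|y(\xi)-y(\zeta)|^2-d_0^2-|u(\xi)-u(\zeta)|^2=O(E).$$
For $R_1$ large, Lemma \ref{flex} yields $u(\xi)=W\xi+b+O(E)$ on a ball which contains $B_{R+2}(z)$ and an affine basis of $\Lambda$. Here $W$ is skew and $|W|\le C\sqrt E$. Consequently $y(\xi)=e^W\xi+b+O(E)$, as required. \qed

\section{The scaling of the deficit - a proof of Theorem \ref{main}}

Let $\eps=d/d_0$. We work with the metric $g_\eps$ and denote the total volume by $V$. Let $X$ be a $d_0$-separated set of cardinality $N(d)$, so that:
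$$V\,\D(d)=V-\#X,\qquad\#X\le CV.$$
For $q\in\M$ define $e_R(q)=e_R(\exp_q^{-1}X,0)$, where $\exp_q^{-1}$ is taken on the ball of radius $R+2$.

In normal coordinates at $p$, write $A=A_p$. By (\ref{expand}), the Christoffel symbols are $O(\eps)$ for $|x|\le c/\eps$. So for bounded $|y-x|$, and in a suitable orthonormal frame at $x$:
\begin{equation}\label{chart}
\exp_x^{-1}y=A(x)(y-x)+O(\eps).
\end{equation}
We shall also use an immediate property of $e_R$. If the points of a set are moved by at most $s\le1/2$ and the center by at most $k$, then the new value of $e_R$ is at most $s$ plus the old value of $e_{R+k+1}$.

\smallskip

{\bf 1.} We first show that for every $R$:
\begin{equation}\label{global}
c\int_\M e_R(q)~\mathrm dq\le V\big(\D(d)+C\eps\big).
\end{equation}
Let $\ell=\eps^{-1/2}$ and $p\in\M$. On $B_{2\ell}$ we have $A=\Id+O(\eps)$. Hence, for a suitable $\theta=1+C\eps$, the set $Y=\theta\exp_p^{-1}(X\cap B(p,2\ell))$ is $d_0$-separated. By (\ref{chart}), for $q\in B(p,\ell/2)$:
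$$e_R(q)\le e_{R+2}(Y,\theta\exp_p^{-1}q)+C\eps.$$
Apply Theorem \ref{stab} to $Y$, with $\theta\ell$ in place of $\ell$. Since $\ell^{n-2}=\eps\ell^n$, we obtain:
$$c\int_{B(p,\ell/2)}e_R(q)~\mathrm dq\le\int_{\R^n}\chi_\ell^2-\sum_{x\in X}\chi\big(\mathrm{dist}(p,x)/\ell\big)^2+C\eps\ell^n.$$
For each $x$ we have $\int_\M\chi(\mathrm{dist}(p,x)/\ell)^2~\mathrm dp=(1+O(\eps))\int_{\R^n}\chi_\ell^2$. Integrating in $p$ and dividing by $\int\chi_\ell^2\simeq\ell^n$ gives (\ref{global}). In particular, $\D(d)\ge-Cd$ on every manifold.

\smallskip

{\bf 2.} Fix $\alpha\in(0,1/2)$ and let $r$ be as in Theorem \ref{curv}. We construct a lattice field on $B_{2r}$, in normal coordinates at any given point $p$. Choose $R_0$ so large that every ball of radius $R_0-5$ contains points $\xi,\xi+v_1,\dots,\xi+v_n$ with $\xi\in\Lambda$.

For $x\in B_{2r}$, put $s_x=e_{R_0+1}(x)+C\eps$. If $s_x<1$, then (\ref{chart}) provides $T_x\in G$ such that the affine map:
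$$F_x(y)=T_xx+T_x'A(x)(y-x)$$
sends $X$ to a set which is $s_x$-close to $\Lambda$ on $B_{R_0}(T_xx)$. If $s_x\ge1$, choose $T_x$ arbitrarily.

Let $|x-y|\le1$ and $s=s_x+s_y$. We claim that the left hand side of (\ref{field}) is at most $Cs$. It is always bounded by a constant, so we may assume that $s$ is small. Consider $F=F_xF_y^{-1}$, whose linear part is within $C\eps$ of $T_x'(T_y')^{-1}$.

Each point of $\Lambda\cap B_{R_0-5}(T_yy)$ lies within $s_y$ of $F_y(\zeta)$ for some $\zeta\in X$, and $F_x(\zeta)$ lies within $s_x$ of $\Lambda$. So $F$ sends these lattice points to within $Cs$ of $\Lambda$. By Lemma \ref{affine} and (\ref{change}), there is $\gamma\in\Gamma$ with $|F-\gamma|_{T_yy,1}\le Cs$. Since $F(T_yy)=F_x(y)$, the claim follows.

Finally, let $R=R_0+7$. For every $q\in B_1(x)$ we have $s_x+s_y\le C(e_R(q)+\eps)$. Averaging in $q$, we see that $\{T_x\}$ is a lattice field controlled by $(A_p,\mu)$, where:
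$$\mu=C\big(e_R(q)+\eps\big)~\mathrm dq\qquad\mbox{on } B_{2r+1}.$$

\smallskip

{\bf 3.} Assume that $g$ is not flat. There are $K_0>0$ and a nonempty open set $\mathcal O\subset\M$ at each point of which some sectional curvature has absolute value at least $K_0$. By step 2 and Theorem \ref{curv}:
$$\int_{B(p,3r)}\big(e_R(q)+\eps\big)~\mathrm dq\ge c\,\eps^2r^{n+2}\qquad\forall p\in\mathcal O.$$
We can find at least $cV/r^n$ disjoint balls $B(p,3r)$ with centers in $\mathcal O$. Summing over them and using (\ref{global}), we get:
$$\D(d)\ge c\,\eps^2r^2-C\eps\ge c\,\eps^{(2+4\alpha)/(3+2\alpha)}-C\eps.$$
The exponent $(2+4\alpha)/(3+2\alpha)$ is less than $1$, and it tends to $2/3$ as $\alpha\to0$. This proves the lower bound in (i).

\smallskip

{\bf 4.} It remains to construct dense packings. Let $1\le\ell\le c/\eps$. Fix a smooth triangulation of $\M$, and cut each simplex by a cubical grid in its affine coordinates. This divides $(\M,g_\eps)$ into cells of diameter at most $C\ell$, in such a way that the $d_0$-neighborhood of the cell boundaries has volume at most $CV/\ell$. Let $\mathcal V_j$ be the cells with this neighborhood removed.

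Normal coordinates centered in a cell are bilipschitz on it, with constant $\theta=1+C\eps^2\ell^2$. Averaging over translations, we find a translate of $\theta\Lambda$ with at least $\theta^{-2n}\,\mathrm{vol}\,\mathcal V_j$ points in the image of $\mathcal V_j$. The preimages of all these points, over all $j$, form a $d_0$-separated set. Hence:
$$\D(d)\le C\big(\ell^{-1}+\eps^2\ell^2\big).$$
The choice $\ell=\eps^{-2/3}$ gives the upper bound in (i). If $g$ is flat, we may take $\theta=1$ and $\ell=c/\eps$, so that $\D(d)\le Cd$. Together with step 1, this proves (ii). \qed

\medskip

\noindent{\bf Proof of Corollary \ref{tammes}.}
The statement about codes is Theorem \ref{main} (i) for $\M=\mathbb S^n$. On $\mathbb S^2$ we have $1-\D(d)=\frac{\sqrt3}{8\pi}d^2N(d)$. Moreover, $N(d_N)\ge N$, while $N(d)<N$ for $d>d_N$. Apply the lower bound at $d=d_N$, and the upper bound as $d$ decreases to $d_N$. For every $\beta>2/3$ and all large $N$, this gives:
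$$1-Cd_N^{2/3}\le\frac{\sqrt3}{8\pi}\,N d_N^2\le1-c\,d_N^\beta.$$
Since $d_N\simeq N^{-1/2}$, taking square roots yields the claim. Chordal and geodesic distances differ here by $O(N^{-3/2})$, so the formula holds for either. \qed

\end{document}
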